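# Global well-posedness of the periodic stochastic KdV equation in $H^{-1}$, for white and rougher noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on the circle, forced by additive space-time white noise, is globally well-posed for every initial datum in $H^{-1}$. For each $\gamma<\frac12$ we also prove global well-posedness for noise that is $\gamma$ derivatives rougher than white, with data in $H^{\gamma-1}$. At $\gamma=\frac12$ the smooth approximations diverge instantly in $H^{-1}$. As a consequence of the first result, the local solutions constructed by Oh never blow up. The main new estimate is an off-diagonal bound for the derivatives of the KdV frequencies with respect to the actions, uniform on compact subsets of $H^{-1}$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. We write $H^s$ for the real Sobolev spaces on $\mathbb T$, $[q]$ for the mean of $q$, and $H^s_0$ for the mean-zero subspace. We study

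$$dq=(-q_{xxx}+6qq_x)\,dt+\phi\,dW,\qquad q(0)=q_0. \tag{1}$$

Here $W=\sum_j\beta_je_j$ is a cylindrical Wiener process on $L^2$, with $(e_j)$ an orthonormal basis. The filtration satisfies the usual conditions, and initial data are always $\mathcal F_0$-measurable. We write $\mathrm{HS}$ for the Hilbert–Schmidt operators from $L^2$ to $H^{-1}$.

The substitution $q(t,x)=-\frac{(2\pi)^2}{6}u((2\pi)^3t,2\pi x)$ turns the white-noise equation of [Oh] into (1), with $\phi$ a multiple of the identity.

### Previous results

- De Bouard, Debussche and Tsutsumi [DDT] proved local well-posedness when $\phi$ is Hilbert–Schmidt from $L^2$ to $H^s$ with $s>-\frac12$. They proved global well-posedness in $L^2$ when $s=0$. White noise is excluded.
- Oh [Oh] proved local well-posedness for white noise in the space $\widehat b^s_{p,\infty}$, whose norm is $\sup_j\|\langle n\rangle^s\hat q(n)\|_{\ell^p(|n|\sim2^j)}$. Here $p$ is slightly above $2$, $s$ is slightly above $-\frac12$, and $sp<-1$.
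- Oh, Quastel and Sosoe [OQS] made these solutions global when the datum is an independent spatial white noise. They also allow the zero datum, and a nondegenerate white noise plus an $L^2$ function. They raise the problem of general deterministic data, and ask whether the perturbation determinant of [KVZ] can be used for (1).
- The unforced equation is globally well-posed in $H^{-1}$, by Kappeler and Topalov [KT]; see also Killip and Vişan [KV]. It is ill-posed in $H^s$ for $s<-1$, by Molinet [Mo].

Related recent work treats unconditional uniqueness by normal forms [GOSW], and deterministic damping and forcing in $H^{-1}$ [Sh]. To my knowledge, for white-noise forcing, global existence was open for general deterministic data, even smooth data, and local well-posedness was open in $H^{-1}$.

### New results

At this regularity $q^2$ is not defined. We call $q$ a *solution* if it is adapted, is continuous in $H^{-1}$, and satisfies (1) written in Birkhoff coordinates. Section 2 gives the precise definition. Classical solutions are solutions in this sense, so part (b) below also identifies the solution without coordinates: it is the common limit of all smooth approximations.

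Section 2 also defines Borel sets $X_\gamma$ with $H^{\gamma-1}\subset X_\gamma\subset H^{-1}$ and $X_0=H^{-1}$.

**Theorem 1.** *Let $0\le\gamma<\frac12$ and let $\phi:L^2\to H^{-\gamma}$ be bounded. Suppose that $q_0\in H^{\gamma-1}$ almost surely, or more generally that $q_0\in X_\gamma$ almost surely.*

*(a) Equation (1) has a unique global solution $q$. Its paths lie in $C([0,\infty);H^{-1})$ and stay in $X_\gamma$.*

*(b) Let $q^N$ be any solutions driven by $W$, with data $q_0^N$ and operators $\phi_N$. Suppose $q^N_0\to q_0$ in probability in $H^{-1}$ and $\phi_N\to\phi$ in $\mathrm{HS}$. Then $q^N\to q$ in probability in $C([0,T];H^{-1})$ for every $T$.*

*(c) Let $-1\le s<-\frac12-\gamma$. If also $q_0\in H^s$, then $q\in C([0,\infty);H^s)$ almost surely. If in (b) the data converge in probability in $H^s$ and $\sup_N\|\phi_N\|_{L^2\to H^{-\gamma}}<\infty$, then the convergence holds in $C([0,T];H^s)$.*

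With $\gamma=0$, this says that **KdV with additive space-time white noise is globally well-posed in $H^s$ for every $s\in[-1,-\frac12)$.** No smallness, randomness or moment condition is imposed on the datum.

The next result makes Oh's solutions global in their own space.

**Theorem 2.** *Let $\phi$ be bounded on $L^2$, and let $2<p<3$ and $-\frac12\le s<-\frac1p$. If $q_0\in\widehat b^s_{p,\infty}$ almost surely, then almost surely*
$$\sup_{t\le T}\|q(t)\|_{\widehat b^s_{p,\infty}}<\infty\quad\text{for every }T.$$
*If $q_0$ lies in the closure of $C^\infty$ in this norm, then $q$ is continuous in this norm.*

Oh's solution is a limit of solutions with Fourier-truncated data and noise. By Theorem 1(b), it agrees with ours on its interval of existence.

The space $H^{-1}$ in Theorem 1(b) cannot be replaced by $H^s$ with $s<-1$, already for $\phi=0$, by [Mo]. The restriction $\gamma<\frac12$ is also sharp for an $H^{-1}$ theory.

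**Theorem 3.** *Let $q^N$ be solutions with arbitrary data and $\phi_N=P_{\le N}(1-\partial_x^2)^{\gamma/2}$, where $\gamma\ge\frac12$ and $P_{\le N}$ is the Fourier truncation. Then $\sup_{t\le T}\|q^N(t)\|_{H^{-1}}\to\infty$ in probability, for every $T>0$.*

We do not claim a modulus of continuity in Theorem 1(b). For $\gamma>0$, we do not claim uniqueness for data outside $X_\gamma$.

### Method

We write (1) in Birkhoff coordinates, as Kuksin and Piatnitski [KPi] did for smooth noise. The perturbation determinant, used as in [KVZ, KV], gives compactness.

The main difficulty is uniqueness. The coordinates rotate with frequencies $\omega_n$ whose Lipschitz constants on $H^{-1}$ grow like $n$, so a Gronwall argument in $H^{-1}$ does not close. We show that differences of frequencies are controlled by nearby differences of actions (Proposition 8). We also show that the Itô equations of the actions have Lipschitz coefficients in a norm strong enough to use this control (Lemma 7). The Gronwall argument then closes for the coordinates and the actions together.

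## 2. Quoted facts and the notion of solution

Write $\|\cdot\|$ for the $H^{-1}$ norm, $D$ for the Fréchet derivative, $\nabla$ for the $L^2$ gradient, and $\langle x\rangle=1+|x|$. Let $h^a$ be the real Hilbert space of complex sequences with $\sum_{n\ge1}n^{2a}|c_n|^2<\infty$, and let $\mathbf e_n$ be the unit sequences.

**(F1) Birkhoff coordinates** ([KP], [KMT]; summarized in [KMMT, §2]). Let $z_n$ be the complex Birkhoff coordinates and put $v_n=z_n/\sqrt n$. For each $s\ge-1$, the map $V=(v_n)_{n\ge1}$ is a real-analytic diffeomorphism of $H^s_0$ onto $h^{s+1}$. It satisfies $V(0)=0$ and $|Dv_n(0)h|=|\hat h(n)|/(\sqrt{2\pi}\,n)$. The actions are $I_n=n|v_n|^2$. The canonical relations for the bracket $\int\nabla f\,\partial_x\nabla g$ read

$$DV(q)\big[\partial_x\nabla\operatorname{Re}(\bar\zeta v_n)\big]=\frac{i\zeta}{2n}\,\mathbf e_n\qquad(q\in H_0^{-1},\ \zeta\in\mathbb C). \tag{2}$$

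**(F2) Frequencies** ([KP], [KT]). There are continuous real functions $\omega_n$ on $H^{-1}_0$, depending only on the actions, such that for $q\in H^2_0$
$$Dv_n(q)[-q_{xxx}+6qq_x]=i\omega_nv_n,\qquad Dv_n(q)[q_x]=2\pi in\,v_n .$$
The second identity expresses $\frac12\int q^2=\sum2\pi nI_n$.

**(F3) The discriminant** ([KP], [KMT], [KMMT, §2], [KM, §2]). For $q\in H_0^{-1}$, let $\Delta(\lambda)$ be the discriminant of $-\partial_x^2+q$. It is entire in $\lambda$, real on $\mathbb R$, analytic in $q$, and depends only on the actions.

The zeros $\lambda_0<\lambda_1^-\le\lambda_1^+<\lambda_2^-\le\cdots$ of $\Delta^2-4$ are continuous in $q$. Put
$$G_k=[\lambda_k^-,\lambda_k^+],\qquad b_k=\max_\pm|\lambda_k^\pm-\pi^2k^2|/k .$$
Locally uniformly in $q$, the norm $\|b\|_{\ell^2}$ is bounded and $b_k\le\frac12$ for all large $k$.

Let $R=\sqrt{\Delta^2-4}$ be the canonical root. It is holomorphic off $(-\infty,\lambda_0]$ and the nondegenerate $G_k$, and it changes sign across these cuts. The function
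$$F_k(\lambda)=\int_{\lambda_k^+}^\lambda\frac{\partial_\lambda\Delta}{R}$$
is holomorphic on the same set and satisfies $2\cosh F_k=(-1)^k\Delta$. Its boundary values on $G_k$ are real, and $|F_k|\le\pi$ on the two adjacent spectral bands. Away from the cuts and the gaps, $R$ and $F_k$ are analytic in $q$, and $DF_k=D\Delta/R$. If $\Gamma_k$ is a counterclockwise circuit around $G_k$ alone, then

$$I_k=\frac2\pi\int_{G_k}|F_k|\,d\lambda,\qquad DI_k=-\frac1\pi\oint_{\Gamma_k}\frac{D\Delta}{R}\,d\lambda . \tag{3}$$

**(F4) Hill's determinant** ([MW, Ch. 2]). For $\lambda\notin\{4\pi^2j^2:j\in\mathbb Z\}$, let $A_\lambda(q)$ be the matrix with entries
$$\hat q(j-l)\,(4\pi^2j^2-\lambda)^{-1/2}(4\pi^2l^2-\lambda)^{-1/2},\qquad j,l\in\mathbb Z.$$
For mean-zero $q$,

$$\Delta(\lambda)-2=(2\cos\sqrt\lambda-2)\,{\det}_2(1+A_\lambda(q)). \tag{4}$$

This is classical for smooth $q$. It extends to $H^{-1}_0$ by continuity, since $A_\lambda$ is bounded from $H_0^{-1}$ to the Hilbert–Schmidt class (see Lemma 5). On that class $\det_2(1+A)$ is entire and bounded by $\exp(\frac12\|A\|_2^2)$ [Si, Ch. 9]. Its derivatives are therefore bounded on bounded sets.

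**(F5) Finite-gap potentials.** For $I\in(0,\infty)^N$, let $q(I)$ be the smooth potential with $v_k=\sqrt{I_k/k}$ for $k\le N$ and $v_k=0$ for $k>N$. Write $\partial_l=\partial/\partial I_l$. By [KP, Appendix D], for every $n\ge1$ there is an entire function $\psi_n$, with roots $\sigma_m^n\in G_m$, such that

$$\psi_n(\lambda)=\frac2{\pi n}\prod_{m\ne n}\frac{\sigma^n_m-\lambda}{\pi^2m^2},\qquad \frac1{2\pi}\oint_{\Gamma_k}\frac{\psi_n}R\,d\lambda=\delta_{nk}\quad(k\ge1). \tag{5}$$

For $n\le N$ we have $\psi_n=-2\partial_n\Delta$ [KP, Proposition F.3]. Kappeler and Molnar [KM, §3.1] proved

$$\omega_n=(2\pi n)^3-12\sum_{k\le N}k\oint_{\Gamma_k}\frac{F_k^2\psi_n}R\,d\lambda . \tag{6}$$

### Solutions

Extend all these functions of $q$ to $H^{-1}$ by evaluating them at $q-[q]$. Define
$$X_\gamma=\{q\in H^{-1}:\ (n^\gamma v_n(q))_n\in\ell^p\text{ for some }p<\infty\}.$$
By (F1), $X_\gamma$ contains $H^{\gamma-1}$. For $\phi\in\mathrm{HS}$, put
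$$\mathcal Lf(q)=\frac12\sum_jD^2f(q)[\phi e_j,\phi e_j],\qquad \Omega_n(q)=\omega_n(q)+12\pi n[q].$$

**Definition.** A *solution* of (1) is an adapted process $q$, with continuous paths in $H^{-1}$, such that $q(0)=q_0$, $[q(t)]=[q_0]+[\phi W(t)]$, and for every $n\ge1$

$$dv_n(q)=\big(i\Omega_n(q)v_n(q)+\mathcal Lv_n(q)\big)\,dt+Dv_n(q)\phi\,dW. \tag{7}$$

Solutions on $[0,T]$ are defined in the same way.

We use Itô's formula for $C^2$ functions on a Hilbert space [BNVW, Theorem 2.4]. Together with (F2), it shows that every *classical* solution, meaning an adapted solution of (1) with continuous paths in $H^2$, satisfies (7).

We also use the standard fact that global classical solutions exist for the datum $P_{\le N}q_0$ and the operator $P_{\le N}\phi$. Indeed, with $Z=P_{\le N}\phi W$, the function $u=q-Z$ solves KdV with the additional terms $6(Zu)_x+6ZZ_x-Z_{xxx}$. The coefficients are smooth in $x$ and continuous in $t$. The energy method of [BS], the polynomial conservation laws and Gronwall's inequality apply path by path.

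## 3. Estimates on the coordinates

Throughout this section $K\subset H^{-1}$ is compact, $0\le\gamma<\frac12$, and $\phi:L^2\to H^{-\gamma}$ is bounded. Implicit constants may depend on $K$, on $\gamma$ and on a bound for $\|\phi\|_{L^2\to H^{-\gamma}}$. They never depend on integer indices.

The closed convex hull of a compact set is compact. So we may assume that $K$ is convex and contains $0$. For the same reason, smooth maps are Lipschitz on compact sets.

**Lemma 4.** *For $q,\tilde q\in K$, in the norm of linear functionals on $L^2$,*
$$|Dv_n(q)\phi|\lesssim n^{\gamma-1},\qquad |(Dv_n(q)-Dv_n(\tilde q))\phi|\lesssim n^{\gamma-1}\|q-\tilde q\| .$$

*Proof.* Let $g(q)=\nabla\operatorname{Re}(\bar\zeta v_n)(q)$ with $|\zeta|=1$. It has mean zero. Since $DV(q):H_0^{-1}\to\ell^2$ is bounded uniformly on $K$, we have $\|g\|_{H^1}\lesssim1$. By (2),
$$\partial_xg=\frac1{2n}DV(q)^{-1}(i\zeta\mathbf e_n),$$
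so $\|g\|_{L^2}\lesssim\|\partial_xg\|\lesssim n^{-1}$. Interpolation gives $\|g\|_{H^\gamma}\lesssim n^{\gamma-1}$, which is the first bound. Both $DV$ and $(DV)^{-1}$ are Lipschitz on $K$, so the same argument applies to $g(q)-g(\tilde q)$. ∎

To estimate the Itô correction, we use norms adapted to the $n$-th gap. Put
$$r_n(j)=\frac1{\langle j-n\rangle\langle j+n\rangle},\qquad \mu_n(m)=\sum_{j\in\mathbb Z}r_n(j)r_n(j+2m),\qquad \|h\|_{(n)}^2=\sum_{m\ne0}\mu_n(m)|\hat h(m)|^2,$$
and
$$\rho(m)=\sum_{j\in\mathbb Z}\frac1{\langle j\rangle\langle j+m\rangle}\lesssim\frac{\log(2+|m|)}{\langle m\rangle},\qquad \eta_n=n^{\gamma-1}\log(2n).$$

**Lemma 5.**

*(a) $\mu_n(m)\lesssim(n^2+m^2)^{-1}$. Hence $\|h\|_{(n)}\lesssim\|h\|$, and $\|h\|_{(n)}\to0$ as $n\to\infty$ for each $h\in H^{-1}$.*

*(b) $\sum_j\|\phi e_j\|_{(n)}^2\lesssim\eta_n^2$.*

*(c) If $0<a<a'<\frac12$, then $\sum_nn^{2a}\|h\|^2_{(n)}\lesssim_{a,a'}\|h\|^2_{H^{a'-1}}$.*

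*Proof.* We have $r_n(j)\le\frac1{2n}(\langle j-n\rangle^{-1}+\langle j+n\rangle^{-1})$ for all $j$, and $r_n(j)\lesssim j^{-2}$ for $|j|\ge2n$. These give

$$\mu_n(m)\lesssim n^{-2}\big(\rho(2m)+\rho(2m-2n)+\rho(2m+2n)\big), \tag{8}$$

$$\sum_j\langle j\rangle^\beta r_n(j)\lesssim_\beta n^{\beta-1}\log(2n)\qquad(0\le\beta<1). \tag{9}$$

One of $|j|$ and $|j+2m|$ is at least $|m|$. Hence

$$\mu_n(m)\lesssim m^{-2}n^{-1}\log(2n)\qquad(|m|\ge2n). \tag{10}$$

Part (a) follows from (8) and (10).

For (b), the functional $f\mapsto\widehat{\phi f}(m)$ has norm $\lesssim\langle m\rangle^\gamma$ on $L^2$. So $\sum_j|\widehat{\phi e_j}(m)|^2\lesssim\langle m\rangle^{2\gamma}$. Using $\langle m\rangle^{2\gamma}\le\langle j\rangle^{2\gamma}+\langle j+2m\rangle^{2\gamma}$ and (9), we get
$$\sum_m\langle m\rangle^{2\gamma}\mu_n(m)\lesssim\Big(\sum_jr_n(j)\Big)\Big(\sum_j\langle j\rangle^{2\gamma}r_n(j)\Big)\lesssim\eta_n^2 .$$

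For (c), use (10) when $n\le|m|/2$ and (8) otherwise. This gives $\sum_nn^{2a}\mu_n(m)\lesssim|m|^{2a-2}\log^2(2|m|)$ for $m\neq 0$. ∎

**Lemma 6.** *Each $q_*\in H_0^{-1}$ has an open neighbourhood $\mathcal U$ for which there are circles $\Gamma_k$, centred on $\mathbb R$ and of length $\lesssim k$, with the following properties. For $q\in\mathcal U$, the circle $\Gamma_k$ encloses $G_k$ and no other zero of $\Delta^2-4$. Uniformly in $k$, $q\in\mathcal U$ and $\lambda\in\Gamma_k$,*

$$|\pi^2j^2-\lambda|^{-1}\lesssim r_k(j)\quad(j\in\mathbb Z),\qquad|\operatorname{Im}\sqrt\lambda|\lesssim1, \tag{11}$$

$$|\Delta|+|R|^{-1}+|F_k|\lesssim1, \tag{12}$$

$$|D^d\Delta[h_1,\dots,h_d]|\lesssim\prod_{i=1}^d\|h_i\|_{(k)}\qquad(d=1,2,3). \tag{13}$$

*Proof.* For $k\ge k_0$, with $k_0$ large, take $\Gamma_k=\{|\lambda-\pi^2k^2|=k\}$. For $k<k_0$, take a circle that separates $G_k(q_*)$ from the other zeros and misses all the points $\pi^2j^2$. Then (11) holds. By (F3), the circles enclose the right zeros when $\mathcal U$ is small.

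By (11), $\|A_\lambda(h)\|_2\lesssim\|h\|_{(k)}$. So (4) and Lemma 5(a) give (13), the bound $|\Delta|\lesssim1$, and
$$|\Delta-2\cos\sqrt\lambda|\lesssim\|q\|_{(k)}\lesssim\|q_*\|_{(k)}+\|q-q_*\| .$$
For $k\ge k_0$ the constant here does not depend on $k_0$.

On $\Gamma_k$ we have $|\sqrt\lambda-\pi k|\to\frac1{2\pi}$ uniformly as $k\to\infty$, so $|\sin\sqrt\lambda|$ is bounded below. Taking $k_0$ large and $\mathcal U$ small gives $|\Delta^2-4|\gtrsim1$ for $k\ge k_0$. For the finitely many other $k$, this holds by continuity after shrinking $\mathcal U$.

For $k\ge k_0$, the bound $|\Delta|\lesssim1$ holds in the same way on $|\lambda-\pi^2k^2|=2k$. Cauchy's estimate then gives $|\partial_\lambda\Delta|\lesssim1/k$ on $\Gamma_k$. For $k<k_0$ this again holds by continuity. Thus $|\partial_\lambda F_k|\lesssim1/k$ on $\Gamma_k$. The circle meets an adjacent band, where $|F_k|\le\pi$, so $|F_k|\lesssim1$ on it. ∎

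**Lemma 7.** *For $q,\tilde q\in K$,*

$$|\mathcal LI_n(q)|\lesssim n\eta_n^2,\qquad \Big|I_n(q)-\frac{|\hat q(n)|^2}{2\pi n}\Big|\lesssim n\|q\|_{(n)}^3, \tag{14}$$

$$\sum_nn^{-2\gamma}\Big(|\mathcal LI_n(q)-\mathcal LI_n(\tilde q)|^2+|(DI_n(q)-DI_n(\tilde q))\phi|^2\Big)\lesssim\|q-\tilde q\|^2 . \tag{15}$$

*Proof.* Cover the mean-zero projection of $K$ by finitely many of the sets $\mathcal U$. Differentiate the second formula in (3), using $DR=\Delta\,D\Delta/R$. By Lemma 6, on $K$ we have
$$|D^dI_n[h_1,\dots,h_d]|\lesssim n\prod_{i=1}^d\|h_i\|_{(n)}\qquad(d=1,2,3).$$
The case $d=2$ and Lemma 5(b) give the first bound in (14). The case $d=3$, Taylor's formula for $\theta\mapsto I_n(\theta q)$, and (F1) give the second.

The case $d=3$ also gives
$$n^{-\gamma}|\mathcal LI_n(q)-\mathcal LI_n(\tilde q)|\lesssim n^{1-\gamma}\eta_n^2\|q-\tilde q\|=n^{\gamma-1}\log^2(2n)\,\|q-\tilde q\| .$$
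This is square summable because $\gamma<\frac12$. Finally, $DI_n=2n\operatorname{Re}(\bar v_nDv_n)$, so Lemma 4 yields
$$n^{-\gamma}|(DI_n(q)-DI_n(\tilde q))\phi|\lesssim|v_n(q)-v_n(\tilde q)|+|v_n(\tilde q)|\,\|q-\tilde q\| .$$
The map $V$ is bounded and Lipschitz from $K$ to $\ell^2$, so (15) follows. ∎

## 4. The frequency estimate

**Proposition 8.** *For every compact $K\subset H^{-1}$, all $q,\tilde q\in K$ and all $n\ge1$,*
$$|\omega_n(q)-\omega_n(\tilde q)|\le C_K\sum_{l\ge1}\rho(n-l)\,|I_l(q)-I_l(\tilde q)| .$$

*Proof.* **Step 1: reduction to finite-gap potentials.** Put
$$\varepsilon_L=2^{-L}+\sup_{q\in K}\sum_{k\ge L}|v_k(q)|^2,\qquad \mathcal K=\Big\{c\in\ell^2:\sum_{k\ge L}|c_k|^2\le\varepsilon_L\text{ for all }L\ge1\Big\}.$$
Since $\varepsilon_L\to0$, the sets $\mathcal K$ and $K'=V^{-1}(\mathcal K)$ are compact. The set of $I\in(0,\infty)^N$ with $q(I)\in K'$ is convex. We will prove that on this set

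$$|\partial_l\omega_n|\lesssim\rho(n-l)\qquad(n,l\le N), \tag{16}$$

uniformly in $N$.

This suffices. The points $(I_k(q)+k4^{-N})_{k\le N}$ and $(I_k(\tilde q)+k4^{-N})_{k\le N}$ belong to that convex set. Integrate (16) along the segment between them, and let $N\to\infty$ using (F2).

Cover $K'$ by finitely many sets $\mathcal U$ from Lemma 6. At a given $q(I)$ we use the circles of one $\mathcal U$ containing it, and keep them fixed when differentiating. Write $|f|_k=\sup_{\Gamma_k}|f|$.

**Step 2: bounds on $\psi_j$.** Let $S(\lambda)=\sin\sqrt\lambda/\sqrt\lambda$ and $\Sigma_k=\{|\lambda|=\pi^2(k+\frac12)^2\}$. The first bound in (11) also holds on $\Sigma_k$. So for any points $\sigma_m\in G_m$ and any $\lambda\in\Gamma_k\cup\Sigma_k$,

$$\sum_m\Big|\frac{\sigma_m-\pi^2m^2}{\pi^2m^2-\lambda}\Big|\lesssim\sum_m\frac{b_m}{\langle k-m\rangle}. \tag{17}$$

By Cauchy–Schwarz and (F3), the right side is uniformly bounded. For a fixed potential it tends to $0$ as $k\to\infty$.

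The product formula for the sine turns (5) into
$$\psi_j(\lambda)=\frac{2\pi j}{\pi^2j^2-\lambda}\,S(\lambda)\prod_{m\ne j}\Big(1+\frac{\sigma^j_m-\pi^2m^2}{\pi^2m^2-\lambda}\Big).$$
Hence $|\psi_j|\lesssim j\,r_k(j)\,|S|$ on $\Gamma_k\cup\Sigma_k$. By (11), $|S|_k\lesssim1/k$. We obtain

$$|\psi_j|_k\lesssim\frac1{k\langle k-j\rangle},\qquad\text{and}\qquad|\psi_j|\lesssim\frac jk|S|\ \text{ on }\Gamma_k\cup\Sigma_k. \tag{18}$$

**Step 3: a bound on $f=\partial_l\psi_n=-2\partial_l\partial_n\Delta$.** We expand $f$ in the functions $\psi_j$, by an interpolation argument of the kind used in [MT] and [KP].

The function $f$ is entire and real on $\mathbb R$, so its periods $c_j=\frac1{2\pi}\oint_{\Gamma_j}f/R\,d\lambda$ are real. Differentiating the normalization in (5) gives
$$c_j=-\frac1{4\pi}\oint_{\Gamma_j}\frac{\Delta\,\psi_n\psi_l}{R^3}\,d\lambda .$$
By (12) and (18),

$$\sum_jj|c_j|\lesssim\sum_j\frac1{\langle j-n\rangle\langle j-l\rangle}\le\rho(n-l). \tag{19}$$

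By (18) and (19), the series $\sum_jc_j\psi_j$ converges uniformly on each $\Sigma_k$. Its sum is therefore entire, and it is $O(|S|/k)$ on $\Sigma_k$.

The function $f$ is also $O(|S|/k)$ on $\Sigma_k$, with a constant that may depend on $I$, $n$ and $l$. To see this, note that the linear term in the Picard series for $\Delta$ is $[q]S=0$. Hence, for $|\lambda|\ge1$,
$$\Delta=2\cos\sqrt\lambda+O\big(|\lambda|^{-1}e^{|\operatorname{Im}\sqrt\lambda|}\big)$$
uniformly on bounded sets of complex mean-zero $L^2$ potentials. By Cauchy's estimates, the first two $q$-derivatives of $\Delta$ obey the same bound as the remainder. The map $I\mapsto q(I)$ is smooth into $L^2$, and $|\sin\sqrt\lambda|\gtrsim e^{|\operatorname{Im}\sqrt\lambda|}$ on $\Sigma_k$. This gives the asserted bound on $f$.

Let $g=f-\sum_jc_j\psi_j$. It is real on $\mathbb R$, and all its periods vanish by (5). It follows that $g$ has a zero $\sigma_m$ in each $G_m$. If $G_m$ is an interval, this is because $\int_{G_m}g\,(\Delta^2-4)^{-1/2}d\lambda=0$. If $G_m$ is a point, $R$ has a simple zero there and the residue of $g/R$ vanishes.

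By (17), the product $P=\prod_m(\sigma_m-\lambda)/(\pi^2m^2)$ equals $(1+o(1))S$ on $\Sigma_k$ as $k\to\infty$. So $g/P$ is entire and is $O(1/k)$ on $\Sigma_k$. The maximum principle gives $g=0$.

Thus $f=\sum_jc_j\psi_j$. Now (18) and (19) give the uniform bound

$$|f|_k\lesssim k^{-2}\rho(n-l). \tag{20}$$

**Step 4: conclusion.** Differentiating (6) gives
$$\partial_l\omega_n=6\sum_{k\le N}k\oint_{\Gamma_k}\Big(\frac{2F_k}{R^2}-\frac{F_k^2\Delta}{R^3}\Big)\psi_n\psi_l\,d\lambda-12\sum_{k\le N}k\oint_{\Gamma_k}\frac{F_k^2f}R\,d\lambda .$$
By (12) and (18), the first sum is $\lesssim\sum_k\langle k-n\rangle^{-1}\langle k-l\rangle^{-1}\le\rho(n-l)$.

In the second sum, shrink $\Gamma_k$ onto $G_k$. There $|R|=2\sinh|F_k|\ge2|F_k|$. By (3) and the maximum principle,
$$\Big|\oint_{\Gamma_k}\frac{F_k^2f}R\,d\lambda\Big|\le|f|_k\int_{G_k}|F_k|\,d\lambda=\frac\pi2I_k|f|_k .$$
By (20), the second sum is $\lesssim\rho(n-l)\sum_kI_k/k\le\varepsilon_1\rho(n-l)$. This proves (16). ∎

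## 5. A priori bounds

**Lemma 9.** *Let $q$ be a solution with $\phi\in\mathrm{HS}$, and let $f\in C^2(H^{-1})$ depend only on the actions. Then*
$$df(q)=\mathcal Lf(q)\,dt+Df(q)\phi\,dW.$$

*Proof.* Let $U(t)$ be the diagonal unitary operator with entries $\exp(-i\int_0^t\Omega_n(q)\,dt')$. By (7), $w=UV(q)$ satisfies
$$dw=U\mathcal LV(q)\,dt+U\,DV(q)\phi\,dW$$
in each coordinate. The coefficients are locally bounded in time, in $\ell^2$ and in Hilbert–Schmidt norm respectively. So the identity holds in $\ell^2$.

The function $g=f\circ V^{-1}$ satisfies $g\circ U=g$. Hence $Dg(Uc)[Uh]=Dg(c)[h]$, and similarly for $D^2g$. Apply Itô's formula to $g(w)=f(q)$. The factors $U$ cancel, and the chain rule for $f=g\circ V$ gives the claim. ∎

For $\kappa\ge1$, let $A=A_{-\kappa^2}$. The matrix $A(q)$ is self-adjoint. Put $Q_\kappa(q)=\kappa\|A(q)\|_2^2$ and $Q_\kappa(\phi)=\sum_jQ_\kappa(\phi e_j)$. With absolute constants,

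$$Q_\kappa(q)\asymp\sum_{m\ne0}\frac{|\hat q(m)|^2}{m^2+\kappa^2}. \tag{21}$$

Indeed, $\sum_j(j^2+\kappa^2)^{-1}((j+m)^2+\kappa^2)^{-1}\asymp\kappa^{-1}(m^2+\kappa^2)^{-1}$. The terms with $|j|\le\kappa$ give the lower bound. For the upper bound, one of $|j|$ and $|j+m|$ is at least $|m|/2$.

On the set $\{Q_\kappa\le\kappa/4\}$ we have $\|A(q)\|_2\le\frac12$. There we define, following [KVZ],
$$\alpha(q)=-\kappa\log{\det}_2(1+A(q))=\kappa\operatorname{tr}\big(A(q)-\log(1+A(q))\big).$$
On this set $D\alpha$ is bounded, and
$$D^2\alpha(q)[h,h]=\kappa\big\|(1+A(q))^{-1/2}A(h)(1+A(q))^{-1/2}\big\|_2^2 .$$
Since $x^2/3\le x-\log(1+x)\le x^2$ for $|x|\le\frac12$, we get

$$\tfrac13Q_\kappa(q)\le\alpha(q)\le Q_\kappa(q),\qquad\tfrac29Q_\kappa(\phi)\le\mathcal L\alpha(q)\le2Q_\kappa(\phi). \tag{22}$$

By (4), the determinant depends only on the actions, so Lemma 9 applies to it. Let $0<\theta\le\kappa/4$, and let $\tau$ be the first time at which $Q_\kappa(q(t))\ge\theta$. Itô's formula for the logarithm gives, on the event $\{\tau>0\}$,

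$$\mathbb E\big[\alpha(q(T\wedge\tau))\mid\mathcal F_0\big]=\alpha(q_0)+\mathbb E\Big[\int_0^{T\wedge\tau}\mathcal L\alpha(q)\,dt\ \Big|\ \mathcal F_0\Big]. \tag{23}$$

**Proof of Theorem 3.** Fix $\Lambda>0$. By (21), we can choose $\kappa$ so that $\|q\|\le\Lambda$ implies $Q_\kappa(q)<\kappa/4$. Take $\theta=\kappa/4$, and let $\tau_N$ be the corresponding stopping time for $q^N$. By (22) and (23),
$$\tfrac29Q_\kappa(\phi_N)\,\mathbb E[T\wedge\tau_N]\le\kappa/4 .$$
For $\gamma\ge\frac12$, (21) shows that $Q_\kappa(\phi_N)\to\infty$. Hence $\mathbb P(\sup_{t\le T}\|q^N(t)\|\le\Lambda)\le\mathbb P(\tau_N\ge T)\to0$. ∎

**Lemma 10.** *Let $q^N$ be solutions whose data are tight in $H^{-1}$ and whose operators $\phi_N$ converge in $\mathrm{HS}$. Then $(q^N)$ is tight in $C([0,T];H^{-1})$. For each $\varepsilon>0$ there is a compact $K\subset H^{-1}$ such that*

$$\mathbb P\big(q^N(t)\in K\text{ for all }t\le T\big)\ge1-\varepsilon\quad\text{for all }N. \tag{24}$$

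*Proof.* By (22) and (23), for $0<\theta\le\frac14$,
$$\mathbb P\Big(\sup_{t\le T}Q_\kappa(q^N(t))\ge\theta\Big)\le\mathbb E\min\Big\{1,\ \frac3\theta\big(Q_\kappa(q_0^N)+2TQ_\kappa(\phi_N)\big)\Big\}.$$
By (21), as $\kappa\to\infty$ we have $Q_\kappa\to0$ uniformly on compact subsets of $H^{-1}$ and of $\mathrm{HS}$. So the right side tends to $0$ uniformly in $N$.

For each $i\ge1$, choose $\kappa_i$ so that the right side with $\theta=4^{-i}$ is at most $2^{-i-1}\varepsilon$. By Doob's inequality, choose $\Lambda$ with $\mathbb P(\sup_{t\le T}|[q^N(t)]|>\Lambda)\le\varepsilon/2$ for all $N$. Then (24) holds for
$$K=\{q:\ |[q]|\le\Lambda,\ Q_{\kappa_i}(q)\le4^{-i}\text{ for all }i\}.$$
By (21), this closed set is bounded and has uniformly small Fourier tails. So it is compact.

Stop $q^N$ when it leaves $K$. For each $n$, the coefficients in (7) are then bounded uniformly in $N$. The stopped process $v_n(q^N)$ therefore has increments with fourth moment at most $C_n|t-t'|^2$. The same holds for the mean.

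By Kolmogorov's criterion, outside a further event of probability $\varepsilon$, each of these countably many coordinates obeys a Hölder bound independent of $N$. The coordinates are continuous and separate the points of the compact set $K$. Hence the $K$-valued paths obeying these bounds are equicontinuous in $H^{-1}$. The Arzelà–Ascoli theorem gives tightness. ∎

**Lemma 11.** *Let $q$ be a solution with $\phi:L^2\to H^{-\gamma}$ bounded, $0\le\gamma<\frac12$. For every $\delta>0$,*
$$M_\delta(q):=\sup_{n\ge1}\sup_{t\le T}n^{1-\gamma-\delta}\,\Big||v_n(q(t))|-|v_n(q_0)|\Big|<\infty\quad\text{almost surely.}$$
*For a sequence as in Lemma 10 with $\sup_N\|\phi_N\|_{L^2\to H^{-\gamma}}<\infty$, the variables $M_\delta(q^N)$ are tight.*

*Proof.* Let $\tau$ be the exit time from a compact set $K$. By Lemmas 9, 7 and 4, before time $\tau$ the process $|v_n|^2=I_n/n$ has drift $O(\eta_n^2)$ and diffusion coefficient $O(|v_n|\eta_n)$.

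By Itô's formula, $Y_n=(|v_n|^2+\eta_n^2)^{1/2}$ has drift and diffusion coefficient $O(\eta_n)$. Also $0\le Y_n-|v_n|\le\eta_n$. For every $m\ge2$, the Burkholder–Davis–Gundy inequality gives
$$\mathbb E\sup_{t\le T\wedge\tau}\Big||v_n(q(t))|-|v_n(q_0)|\Big|^m\lesssim_{m,T}\eta_n^m .$$
Take $m>1/\delta$, apply Markov's inequality and sum over $n$. This gives
$$\mathbb P(M_\delta>\Lambda)\le\mathbb P(\tau<T)+C\Lambda^{-m}.$$
Both claims now follow from (24). ∎

## 6. Pathwise uniqueness

**Proposition 12.** *Let $\phi$ and $q_0$ be as in Theorem 1. Two solutions $q,\tilde q$ on $[0,T]$, with the same filtration, Wiener process and datum $q_0$, coincide almost surely.*

*Proof.* **Localization.** Fix $\varepsilon>0$. Choose a finite $p>2$ so large that $(1-2\gamma)p>1$, and that $(n^\gamma v_n(q_0))\in\ell^p$ with probability at least $1-\varepsilon$. By Lemma 11,

$$\sup_{t\le T}n^\gamma|v_n(q(t))|\le n^\gamma|v_n(q_0)|+M_\delta(q)\,n^{2\gamma-1+\delta}. \tag{25}$$

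The last sequence lies in $\ell^p$ for small $\delta$. The same holds for $\tilde q$.

The sets $\{\|(n^\gamma v_n)\|_{\ell^p}\le\Lambda\}$ are closed in $H^{-1}$ by Fatou's lemma. Intersect one of them, for large $\Lambda$, with a compact set given by (24). We obtain a compact set $K$ on which $\|(n^\gamma v_n)\|_{\ell^p}\le\Lambda$, such that the first time $\tau$ at which $q$ or $\tilde q$ leaves $K$ satisfies $\mathbb P(\tau<T)\le4\varepsilon$.

Put
$$u_n=v_n(q)-v_n(\tilde q),\qquad y_n=n^{-\gamma}\big(I_n(q)-I_n(\tilde q)\big),\qquad \xi_n=\omega_n(q)-\omega_n(\tilde q).$$
The two solutions have the same mean. Hence $\Omega_n(q)-\Omega_n(\tilde q)=\xi_n$, and $\|q-\tilde q\|\lesssim\|u\|_{\ell^2}$ before time $\tau$. The function $E(t)=\mathbb E\|u(t\wedge\tau)\|_{\ell^2}^2$ is bounded on $[0,T]$.

**The actions.** Apply Lemma 9 to each $I_n$. Since $y(0)=0$, the Itô isometry and (15) give

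$$\mathbb E\|y(t\wedge\tau)\|_{\ell^2}^2\lesssim\int_0^tE(t')\,dt'. \tag{26}$$

**The frequencies.** Define $\nu\in(2,\infty)$ by $\frac1\nu+\frac1p=\frac12$. Before time $\tau$, Proposition 8 gives
$$n^{-\gamma}|\xi_n|\lesssim\sum_{l\le2n}\rho(n-l)|y_l|+n^{-\gamma}\sum_{l>2n}l^{\gamma-1}\log(2l)\,|y_l| .$$
The kernel $\rho$ lies in $\ell^\beta$ for every $\beta>1$. By Young's inequality, the first term has $\ell^\nu$ norm $\lesssim\|y\|_{\ell^2}$. By Cauchy–Schwarz and $\gamma<\frac12$, the second term is $\lesssim n^{-1/2}\log(2n)\|y\|_{\ell^2}$, which obeys the same $\ell^\nu$ bound. Hölder's inequality now gives

$$\|(\xi_nv_n(q))\|_{\ell^2}\le\Lambda\|(n^{-\gamma}\xi_n)\|_{\ell^\nu}\lesssim\|y\|_{\ell^2}. \tag{27}$$

**The coordinates.** By (7),
$$du_n=\big(i\Omega_n(\tilde q)u_n+i\xi_nv_n(q)+\mathcal Lv_n(q)-\mathcal Lv_n(\tilde q)\big)dt+\big(Dv_n(q)-Dv_n(\tilde q)\big)\phi\,dW .$$
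The first term does not contribute to $d|u_n|^2$, because $\Omega_n$ is real. Since $V$ is analytic and $\phi\in\mathrm{HS}$, the maps $\mathcal LV$ and $DV\phi$ are Lipschitz on $K$, into $\ell^2$ and into the Hilbert–Schmidt operators respectively.

Apply Itô's formula to $|u_n|^2$, take expectations and sum over $n$. By (27) and (26),
$$E(t)\lesssim\mathbb E\int_0^{t\wedge\tau}\big(\|u\|_{\ell^2}^2+\|y\|_{\ell^2}^2\big)\,dt'\lesssim\int_0^tE(t')\,dt' .$$
Gronwall's inequality gives $E=0$. So $q=\tilde q$ on $[0,T]$ with probability at least $1-4\varepsilon$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

## 7. Proof of Theorem 1

**Convergence.** Let $q^N$ be as in (b). We use the criterion of Gyöngy and Krylov [GK, Lemma 1.1]. A sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further subsequence whose joint laws converge to a measure on the diagonal.

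Take two subsequences $q^{N_k}$ and $q^{N'_k}$, and regard $W$ as a continuous $H^{-1}$-valued process. By Lemma 10, the triples $(q^{N_k},q^{N'_k},W)$ are tight in $C([0,T];H^{-1})^3$. By Skorokhod's theorem, a subsequence has copies that converge almost surely to some $(q',q'',W')$.

For each copy, the increments of the Wiener process after time $t$ are independent of the triple up to time $t$. This property passes to the limit. So $W'$ is a cylindrical Wiener process for the augmented filtration generated by $(q',q'',W')$.

The copies satisfy (7), because stochastic integrals of continuous adapted integrands are limits in probability of Riemann sums. For each $n$, the coefficients in (7) are jointly continuous in $(q,\phi)\in H^{-1}\times\mathrm{HS}$. They therefore converge almost surely, uniformly on $[0,T]$. Convergence of the integrands and of the Wiener processes implies convergence of the stochastic integrals in probability in $L^2(0,T)$ [DGT, Lemma 2.1]. The equation for the mean passes to the limit directly.

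Thus $q'$ and $q''$ are solutions driven by $W'$, with operator $\phi$. Their data coincide and have the law of $q_0$, so they lie in $X_\gamma$ almost surely. By Proposition 12, $q'=q''$.

It follows that $q^N$ converges in probability in $C([0,T];H^{-1})$ on the original probability space, for every $T$. The limit is adapted, and the same passage to the limit shows that it is a solution.

**Parts (a) and (b).** Apply this to the classical solutions with data $P_{\le N}q_0$ and operators $P_{\le N}\phi$. These operators converge in $\mathrm{HS}$, because the embedding $H^{-\gamma}\subset H^{-1}$ is Hilbert–Schmidt. We obtain a global solution. It is unique by Proposition 12, and it stays in $X_\gamma$ by (25). Uniqueness also identifies the limit of every sequence in (b).

**Part (c).** Choose $\delta>0$ with $s+\gamma+\delta<-\frac12$. By Lemma 11, for every $L$,
$$\sup_{t\le T}\|\mathbf 1_{n>L}V(q(t))\|_{h^{s+1}}\le\|\mathbf 1_{n>L}V(q_0)\|_{h^{s+1}}+M_\delta(q)\Big(\sum_{n>L}n^{2(s+\gamma+\delta)}\Big)^{1/2}.$$
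The right side tends to $0$ as $L\to\infty$. Each coordinate is continuous in time, so $V(q)\in C([0,T];h^{s+1})$. By (F1), $q\in C([0,T];H^s)$.

Under the additional hypotheses in (c), $V(q_0^N)\to V(q_0)$ in probability in $h^{s+1}$, and the variables $M_\delta(q^N)$ are tight. The same inequality shows that the tails of $V(q^N)$ are small in probability, uniformly in $N$. Together with (b), this gives $V(q^N)\to V(q)$ in probability in $C([0,T];h^{s+1})$. The means converge as well, and (F1) finishes the proof. ∎

## 8. Proof of Theorem 2

Since $s\ge-\frac12$ and $p<3$, we have $s+\frac3p>\frac12$. Since also $s<-\frac1p$, we can choose $a,a'$ with
$$\tfrac23(1+s)<a<a'<\tfrac12+s+\tfrac1p<\tfrac12 .$$
Hölder's inequality on dyadic blocks gives $\widehat b^s_{p,\infty}\subset H^{a'-1}$. By Theorem 1(c) with $\gamma=0$, almost surely $q\in C([0,T];H^{a'-1})$. Fix such a path. The constants below may depend on it, but not on $t\le T$.

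The range of the path is compact in $H^{-1}$. The second bound in (14), together with $|x-y|^2\le|x^2-y^2|$ for $x,y\ge0$, gives
$$\Big||\hat q(t,n)|-\sqrt{2\pi}\,n|v_n(q(t))|\Big|\lesssim n\|q(t)\|_{(n)}^{3/2}.$$
Use this at times $t$ and $0$, and apply Lemma 11. For $n\ge1$,
$$\Big||\hat q(t,n)|-|\hat q_0(n)|\Big|\lesssim n^\delta+n\|q(t)\|_{(n)}^{3/2}+n\|q_0\|_{(n)}^{3/2}.$$

By Lemma 5(c), the sequence $n^{3a/2}\|q(t)\|_{(n)}^{3/2}$ is bounded in $\ell^{4/3}\subset\ell^p$, uniformly in $t\le T$. Choose $\delta>0$ so small that $1+s+\delta\le\frac32a$ and $(s+2\delta)p<-1$. Then
$$\sup_{t\le T}\Big\|\,n^{s+\delta}\big(|\hat q(t,n)|-|\hat q_0(n)|\big)\Big\|_{\ell^p(n\ge1)}<\infty .$$
Since $q$ is real and its mean is bounded on $[0,T]$, the bound in $\widehat b^s_{p,\infty}$ follows.

If $q_0$ lies in the closure of $C^\infty$, the norms of its dyadic blocks tend to zero. By the last display, the same holds for $q(t)$, uniformly in $t\le T$. Each Fourier coefficient is continuous in time, so $q$ is continuous in $\widehat b^s_{p,\infty}$. ∎
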